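# A necessary and sufficient condition for $W^{2,p}$ regularity of the Dirichlet Laplacian on an arbitrary open set

Claude

*Autonomous unpublished manuscript*

**Abstract.** To every bounded open set $\Omega\subset\mathbb R^d$ we attach an explicit geometric weight $\kappa$. We prove that
$$\|\nabla^2u\|_p\approx\|\Delta u\|_p+\|\kappa u\|_p\qquad(0\le u\in H^1_0(\Omega),\ 1<p<\infty),$$
with constants depending only on $d$ and $p$. This characterizes the open sets on which the Dirichlet problem has full $W^{2,p}$ regularity, and in particular those on which the Laplacian is self-adjoint on $H^2\cap H^1_0$. For Lipschitz and NTA domains the criterion becomes a Carleson condition involving only flatness numbers and harmonic measure.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be bounded and open, and let $1<p<\infty$. Write $\delta(x)=\operatorname{dist}(x,\Omega^c)$, and let $G$ be the Green operator of $-\Delta$ on $\Omega$. Call $\Omega$ **$W^{2,p}$-regular** if $G$ maps $L^p(\Omega)$ into $W^{2,p}(\Omega)$.

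For $p=2$ this says that the Laplacian on $H^2\cap H^1_0$ is self-adjoint. Posilicano [Po] starts from the question of when this happens, and studies the self-adjoint extensions that arise when it fails on a polygon. We answer that question for all bounded open sets.

### Previous results

It is classical that $C^{1,1}$ domains are regular. Beyond this, three kinds of results are known.

* **Piecewise smooth domains.** Birman and Skvortsov [BS] proved that a curvilinear polygon is $H^2$-regular exactly when it has no non-convex corner. Cones and polyhedra are treated in [Gr, Dau].
* **Sufficient conditions.** Convex domains are regular for $p\le2$ (Kadlec [Ka], Fromm [Fr]). For $p=2$, a Lipschitz domain is regular if it satisfies a uniform outer ball condition [Ad], is quasi-convex [GM], or has curvature that is small in an isocapacitary sense [CM2, ACCFM]. For general $p$, Maz'ya and Shaposhnikova [MS1, Ch. 14] require the boundary charts to have small Sobolev multiplier norm. They obtain converses under a priori smoothness assumptions.
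* **Counterexamples.** Some $C^1$ domains are not regular for any $p$ [Dah, JK2]. In Maz'ya's examples with boundary $x_d=c|x_1|/\log|x_1|$, regularity depends on the size of $c$; see [CM2].

To my knowledge, no necessary and sufficient condition was known, even for $p=2$ and planar $C^1$ domains.

### The weight

We write $\langle v\rangle_E$ for the mean of $v$ over $E$, and $de$ for normalized measure on the unit sphere. Functions on $\Omega$ are extended by zero.

For $x\in\Omega$ let $\ell(x,e)=\inf\{s>0:x+se\notin\Omega\}$. Following Davies [Dav], define the *mean distance* $m$ by
$$m(x)^{-2}=2d\int \ell(x,e)^{-2}\,de .$$
In a half-space $m=\delta$. In general $\delta/\sqrt{2d}\le m\le\operatorname{diam}\Omega$.

Fix $\gamma=10^{-d}$. For $x\in\mathbb R^d$ and $t>0$ put $B_{x,t}=B(x,\gamma t)$, and call $B'_{x,t}=\frac1{10}B_{x,t}$ the *core*. The pair $(x,t)$ is

* **clear** if $m\ge t$ on at least half of the core;
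* **critical** if it is clear and also $m\le t$ on at least half of the core.

Let $\operatorname{cap}(K;B)$ denote the Dirichlet capacity of a compact set $K$ relative to $B$. Set
$$\beta(x,t)=\inf_{A\text{ affine},\ |\nabla A|=1}\big\langle\min\{1,|m-A|/t\}\big\rangle_{B_{x,t}},\qquad 
\theta(x,t)=t^{2-d}\operatorname{cap}\big(\tfrac12\overline B_{x,t}\setminus\Omega;\,B_{x,t}\big).$$
Both are bounded by constants depending only on $d$. With $\sup\emptyset=0$, define
$$\kappa(y)=\sup_{\substack{(x,t)\text{ critical}\\ y\in B_{x,t}}}\frac{\beta(x,t)}{t^2}\;+\;\sup_{\substack{(x,t)\text{ clear}\\ y\in B_{x,t}}}\frac{\theta(x,t)}{t^2}.$$

The first term measures how far the visible boundary is from being flat. The second measures the capacity of obstacles that most rays miss. Both vanish in a half-space. A pair contributes at $y$ only if $\delta(y)\le Ct$, so $\kappa\le C\delta^{-2}$ in $\Omega$.

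### Results

**Theorem 1.** *There is $C=C(d,p)$ such that, for every bounded open $\Omega\subset\mathbb R^d$ and every nonnegative $u\in H^1_0(\Omega)$ with $\Delta u\in L^p(\Omega)$,*
$$C^{-1}\|\nabla^2u\|_{L^p(\Omega)}\le\|\Delta u\|_{L^p(\Omega)}+\|\kappa u\|_{L^p(\Omega)}\le C\|\nabla^2u\|_{L^p(\Omega)} .$$
*Neither side is assumed finite. In particular, $u\in W^{2,p}(\Omega)$ if and only if $\kappa u\in L^p(\Omega)$.*

**Corollary 2.** *Let $\Omega$ be any bounded open set.*

(a) *$\Omega$ is $W^{2,p}$-regular if and only if the positive operator $\kappa G$ is bounded on $L^p(\Omega)$. In particular, $\Delta$ is self-adjoint on $H^2\cap H^1_0$ if and only if $\kappa G$ is bounded on $L^2$.*

(b) *If $u,v\in H^1_0(\Omega)$ and $|v|\le u$, then $\|\nabla^2v\|_p\le C(d,p)\,(\|\Delta v\|_p+\|\nabla^2u\|_p)$.*

Part (b) is a comparison principle for second derivatives. For instance, if $G1\in W^{2,p}$, then $Gf\in W^{2,p}$ for every bounded $f$.

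When sharp Green function estimates are available, (a) reduces to a test on cubes. The non-tangentially accessible (NTA) domains of [JK1] include all Lipschitz domains. For such a domain let $\omega$ be harmonic measure with a fixed pole, and define
$$\beta_\Omega(x)=\inf_{H\text{ half-space}}\frac{|(\Omega\triangle H)\cap B(x,3\delta(x))|}{\delta(x)^d},\qquad 
d\mu=\Big(\frac{\beta_\Omega(x)\,\omega(B(x,2\delta(x)))}{\delta(x)^d}\Big)^p1_\Omega\,dx .$$
Thus $\beta_\Omega$ is an $L^1$ flatness number of Jones type. Cubes are half-open and axis-parallel, and $\mathcal D(R)$ consists of $R$ and its dyadic descendants.

**Theorem 3.** *Let $\Omega$ be a bounded NTA domain.*

(a) *Theorem 1 holds with $\beta_\Omega/\delta^2$ in place of $\kappa$, with $C$ depending also on $\Omega$.*

(b) *If $0\le f\in C_c^\infty(\Omega)$ and $f\ne0$, then $Gf\in W^{2,p}(\Omega)$ if and only if $\mu(\Omega)<\infty$.*

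(c) *$\Omega$ is $W^{2,p}$-regular if and only if $\mu(\Omega)<\infty$ and, for all cubes $R$ of side at most $\operatorname{diam}\Omega$,*
$$\sum_{Q\in\mathcal D(R),\ Q\cap\partial\Omega\neq\emptyset}|Q|\Big(\frac{\mu(Q)}{\omega(3Q)}\Big)^{p'}\le C\mu(R).\tag{1.1}$$

**Theorem 4.** *Let $\varphi$ map the unit disc $\mathbb D$ conformally onto a bounded domain $\Omega$. Put*
$$d\sigma_1=(1-|z|)^{p'}|\varphi'|^2dA,\qquad d\sigma_2=(1-|z|)^p(\kappa\circ\varphi)^p|\varphi'|^2dA,\qquad P\sigma(z)=\int\frac{d\sigma(w)}{|1-z\bar w|^2}.$$
*Then $\Omega$ is $W^{2,p}$-regular if and only if $\sigma_2$ is finite and, for all Carleson boxes $S$ (including $\mathbb D$),*
$$\int_S P(1_S\sigma_1)^p\,d\sigma_2\le C\sigma_1(S),\qquad \int_S P(1_S\sigma_2)^{p'}d\sigma_1\le C\sigma_2(S).$$

The proofs use several known ideas. Cianchi and Maz'ya [CM1] used rays to the boundary to prove Sobolev inequalities in arbitrary domains. Inequality (2.3) is a boundary version of the Landau-type inequalities in [MS2]. Section 4 uses a stopping argument in the style of Lerner [Le], and an implicitly defined regularized distance as in Lieberman [Li]. Conditions shaped like (1.1) appear in [ARS, PT].

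**Conventions.** Until Section 5, constants depend only on $d$ and $p$. The symbol $M$ denotes the uncentered Hardy–Littlewood maximal operator. The function $u$ is as in Theorem 1, and $f=-\Delta u$ in $\Omega$.

## 2. Two lemmas

Put $g=|\nabla^2u|1_\Omega$ and
$$M_eg(x)=\sup_{s>0}\frac1s\int_0^sg(x+re)\,dr,\qquad \mathcal Mg=\int M_eg\,de .$$
The one-dimensional maximal theorem gives $\|\mathcal Mg\|_p\le C\|g\|_p$. Let $A_x(y)=u(x)+\nabla u(x)\cdot(y-x)$.

**Lemma 5.** *Suppose $g\in L^p$. For almost every $x\in\Omega$, called typical, the following hold for almost every $e$, with $y=x+se$. We have $u(y)\to0$ as $s\uparrow\ell(x,e)$, and*
$$|u(y)-A_x(y)|+s|\nabla u(y)-\nabla u(x)|\le2s^2M_eg(x)\qquad(0<s<\ell(x,e)),\tag{2.1}$$
$$u(y)\ge A_x(y)-s^2M_eg(x)\qquad(s>0).\tag{2.2}$$
*Moreover, at typical points,*
$$\big|u^2/m^2-|\nabla u|^2\big|\le4d\,u\,\mathcal Mg.\tag{2.3}$$

*Proof.* Use precise representatives. On almost every line in a given direction, $u$ is continuous and vanishes off $\Omega$, as one sees by approximating $u$ in $H^1$ by test functions. On each component of the intersection of such a line with $\Omega$, $\nabla u$ is absolutely continuous with derivative bounded by $g$.

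Let $\phi(s)=u(x+se)$, $\ell=\ell(x,e)$ and $N=M_eg(x)$. Then $|\nabla u(y)-\nabla u(x)|\le Ns$ for $s<\ell$, so
$$|\phi(s)-\phi(0)-s\phi'(0)|\le Ns^2/2\qquad(0\le s\le\ell).\tag{2.4}$$
This gives (2.1). Since $\phi\ge0$, the endpoints of the components contribute nonnegative point masses to $\phi''$. Thus $\phi''\ge-g$ on the whole line, which gives (2.2).

Put $a=\phi(0)/\ell$ and $b=\max\{-\phi'(0),0\}$. We claim that $|a^2-b^2|\le2N\phi(0)$. If $\phi(0)=0$, then $a=b=0$. Otherwise, (2.4) at $s=\ell$ gives $|a-b|\le N\ell/2$, which proves the claim when $b\le2a$. When $b>2a$, use (2.4) at $s=2\phi(0)/b<\ell$. Since $\phi(s)\geq 0$, it gives $b^2\le2N\phi(0)$.

Integrating the claim in $e$ yields (2.3). ∎

Rolle's theorem on the same line segments bounds $\|u\|_p+\|\nabla u\|_p$ by $C_\Omega\|g\|_p$. So $g\in L^p$ is equivalent to $u\in W^{2,p}(\Omega)$.

The next lemma does not assume $g\in L^p$. Let $\Lambda$ be the distributional Laplacian in $\mathbb R^d$ of the zero extension of $u$.

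**Lemma 6.** *$\Lambda$ is a finite measure. If $B$ is a unit ball and $\theta=\operatorname{cap}(\frac12\overline B\setminus\Omega;B)$, then*
$$|\Lambda|(\tfrac12B)\le C\int_B(|f|+\theta u),\tag{2.5}$$
$$\theta\,\inf_BA\le C\int_B(|f|+|u-A|)\quad\text{for every affine }A.\tag{2.6}$$

*Proof.* For bounded $\varphi\in H^1(\mathbb R^d)$ put $\nu(\varphi)=\int f\varphi-\int\nabla u\cdot\nabla\varphi$. This vanishes if $\varphi\in H^1_0(\Omega)$.

Given $\varphi\ge0$, apply this fact to $\varphi\min\{1,u/\varepsilon\}$. Since $f$ and $\nabla u$ vanish almost everywhere on $\{u=0\}$, we obtain
$$\nu(\varphi)=\lim_{\varepsilon\to0}\varepsilon^{-1}\int_{\{u<\varepsilon\}}\varphi|\nabla u|^2\ge0.$$
So $\nu$ is a positive functional, and $\Lambda=\nu-f$ is a finite measure.

Let $E$ be the equilibrium potential of $K=\frac12\overline B\setminus\Omega$ in $B$. Let $\lambda=-\Delta E$ be the equilibrium measure, which has mass $\theta$. Take $\zeta\in C_c^\infty(0.9B)$ with $0\le\zeta\le1$ and $\zeta=1$ on $0.6B$. Then
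$$-\Delta(\zeta E)=\lambda-w,\qquad w=2\nabla\zeta\cdot\nabla E+E\Delta\zeta,\qquad|w|\le C\theta .$$
Since $u=0$ quasi-everywhere on $K$,
$$\nu(\zeta E)=\int f\zeta E+\int uw.\tag{2.7}$$

If $\varphi\in C_c^\infty(\frac12B)$ and $0\le\varphi\le1$, then $\varphi(1-E)\in H^1_0(\Omega)$. Hence $\nu(\varphi)=\nu(\varphi E)\le\nu(\zeta E)$, and (2.5) follows.

For (2.6), combine (2.7) with
$$\int Aw=\int A\,d\lambda\ge\theta\inf_BA,\qquad \nu(\zeta E)\le\nu(\zeta)=\int f\zeta+\int(u-A)\Delta\zeta .\qquad∎$$

## 3. The Hessian controls the weight

Assume $g\in L^p$. We prove that, at typical points,
$$\kappa u\le C\big(M(g+\mathcal Mg)+\mathcal Mg\big).\tag{3.1}$$
This gives the second inequality of Theorem 1.

Fix a clear pair $(x,t)$. Rescale so that $B=B_{x,t}$ has radius $1$; then $t=L:=10^d$. Put $N=\langle g+\mathcal Mg\rangle_B$. Choose a typical point $x_0$ in the core with $m(x_0)\ge L$ and $\mathcal Mg(x_0)\le CN$.

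Let $a=u(x_0)$ and $A=A_{x_0}$. By (2.3), $|\nabla A|\le2a/L+CN$. Hence
$$|A-a|\le a/10+CN\quad\text{on }B(x_0,3).\tag{3.2}$$

**Step 1: $u$ is close to $A$ on all of $B$.** Let $V$ be the set of points of $B(x_0,3)$ joined to $x_0$ by a segment in $\Omega$. By the definition of $m$, the directions with $\ell(x_0,e)<3$ have measure at most $9/(2dL^2)$. So $|B(x_0,3)\setminus V|\le|B|/4$. By (2.1) and (2.2),
$$\int_V|u-A|+\int_B(A-u)_+\le CN .$$

Let $y\in B$ be typical and let $z=se$ with $s<1$. Adding (2.2) at $y$ for the directions $\pm e$ gives
$$2(u-A)(y)\le(u-A)(y+z)+(u-A)(y-z)+M_eg(y)+M_{-e}g(y).$$
Both points $y\pm z$ lie in $V$ for at least half of all $z\in B(0,1)$. Averaging over these $z$ gives $(u-A)(y)\le C(N+\mathcal Mg(y))$. Off $\Omega$ we have $u-A\le CN$ by (3.2). Thus
$$\int_B|u-A|\le CN,\qquad u(y)\le2a+C(N+\mathcal Mg(y)).\tag{3.3}$$

To prove (3.1) it now suffices to show that $a\theta(x,t)\le CN$, and that $a\beta(x,t)\le CN$ when the pair is critical. As $\theta$ and $\beta$ are bounded, we may assume that $a>0$ and that $N/a$ is smaller than a suitable dimensional constant. Normalize $a=1$. Then $\frac12\le A\le2$ on $B(x_0,3)$, and $q:=|\nabla A|\le1$.

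**Step 2: the capacity term.** By (2.6) and (3.3), $\theta(x,t)\le CN$.

**Step 3: the flatness term.** Suppose the pair is critical. For $y=x_0+se\in B$ put $\mathcal E(y)=M_eg(x_0)+\mathcal Mg(y)$. Then $\int_B\mathcal E\le CN$.

If $\mathcal E(y)$ is small, then $y\in V$, because (2.1) would force $|A|\le C\mathcal E(y)$ at an exit point of the ray. For almost every such $y$, (2.1) together with (2.3) at $y$ gives
$$\big|m(y)^{-2}-q^2A(y)^{-2}\big|\le C\mathcal E(y).\tag{3.4}$$

By criticality and Chebyshev's inequality, one such $y$ has $m(y)\le L$ and $\mathcal E(y)\le CN$. Hence $q\ge c>0$. Now (3.4) gives
$$\min\{1,|m(y)-A(y)/q|\}\le C\mathcal E(y)$$
where $\mathcal E(y)$ is small, and this inequality is trivial elsewhere. Since $A/q$ has slope one, integration gives $\beta(x,t)\le CN$. ∎

## 4. The weight controls the Hessian

Assume that $F=(|f|+\kappa u)1_\Omega\in L^p$. We prove that $\|\nabla^2u\|_{L^p(\Omega)}\le C\|F\|_p$.

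Below the first critical scale at a point, the boundary acts only as a source term, and singular integral estimates apply. At critical scales that are not flat, $\kappa$ is large enough to bound the smoothed Hessian directly. The flat critical scales are assembled into a manifold, on which we integrate by parts.

### 4.1. Setting

In this section we use only the following properties of $m$.

**(G)** The function $m\geq 0$ is bounded and measurable, vanishes off $\Omega$, and is locally bounded away from zero in $\Omega$. Moreover, $v/m\in L^2(\Omega)$ for every $v\in H^1_0(\Omega)$.

For the mean distance, the last property is Davies' inequality $\int v^2/m^2\le8\int|\nabla v|^2$. It follows by averaging the one-dimensional Hardy inequality over directions.

The conditions "$m\ge t$ on at least half of the core" and "$m\le t$ on at least half of the core" are closed in $t$, and one of them always holds. Therefore:

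$(*)$ If $(x,t_1)$ is clear, $(x,t_2)$ is not, and $t_1<t_2$, then $(x,t)$ is critical for some $t\in[t_1,t_2]$.

In the same way, for each $x\in\Omega$ there is $t(x)\in(0,\sup m]$ such that $(x,t(x))$ is critical and $(x,t)$ is clear for all $t\le t(x)$.

By (2.5) and the definition of $\kappa$,
$$|\Lambda|(\tfrac12B_{x,t})\le C\int_{B_{x,t}}F\qquad\text{for every clear pair.}\tag{4.1}$$

Fix a radial $\eta\in C_c^\infty(B(0,\gamma/10))$ with $\eta\ge0$ and $\int\eta=1$. Write $\eta_t=t^{-d}\eta(\cdot/t)$, and similarly for other kernels. Put $u_t=u*\eta_t$. There is a radial $\psi\in C_c^\infty(B(0,\gamma/10))$ with $\nabla\psi(x)=-x\eta(x)$. Then
$$\Delta u_t=\eta_t*\Lambda,\qquad\partial_tu_t=t\,\psi_t*\Lambda.\tag{4.2}$$

### 4.2. Below the first critical scale

**Lemma 7.** *There is a function $S$ with $\|S\|_p\le C\|F\|_p$ such that*
$$|\nabla^2u_t(x)-\nabla^2u_s(x)|\le S(x)\qquad(x\in\Omega,\ 0<s<t\le2t(x)).$$

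*Proof.* Let $k=\nabla^2\psi$. By (4.2), the difference equals $T_{s,t}\Lambda(x)$, where
$$T_{s,t}\sigma=\int_s^tk_r*\sigma\,\frac{dr}r .$$
The kernel $k$ is smooth, compactly supported and has mean zero. By Calderón–Zygmund theory, $T_*\sigma=\sup_{s<t}|T_{s,t}\sigma|$ is of weak type $(1,1)$ on finite measures. Differentiating the kernel gives
$$|T_{s,t}\sigma(x)-T_{s,t}\sigma(y)|\le CM\sigma(y)\qquad(|x-y|\le s).\tag{4.3}$$

For a dyadic cube $Q$ put $t_Q=10\operatorname{diam}(Q)/\gamma$ and $a_Q=\inf_QMF$. Call $Q$ *admissible* if it contains a point $x_Q\in\Omega$ with $t(x_Q)\ge t_Q$. In that case let $\sigma_Q$ be the restriction of $\Lambda$ to $\frac12B_{x_Q,t_Q}$. By (4.1), its total variation is at most $Ca_Q|Q|$. Also $T_{s,t}\Lambda=T_{s,t}\sigma_Q$ on $Q$ when $t\le t_Q$. For a large constant $C_1$, the set
$$Z_Q=\{y\in Q:T_*\sigma_Q(y)+M\sigma_Q(y)>C_1a_Q\}$$
has measure at most $|Q|/2$.

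Form a family $\mathcal S$ as follows. Start with the maximal admissible cubes. Whenever $Q\in\mathcal S$, add the maximal admissible cubes contained in $Z_Q$. The sets $Q\setminus Z_Q$, for $Q\in\mathcal S$, are pairwise disjoint.

Let $P$ be admissible, and let $Q$ be the smallest member of $\mathcal S$ containing it. Then $P$ contains a point outside $Z_Q$. By (4.3),
$$|T_{s,t}\Lambda|\le Ca_Q\ \text{ on }P\qquad(t_P/2\le s<t\le t_Q).$$

Now fix $x\in\Omega$. Every dyadic $P\ni x$ with $t_P\le t(x)$ is admissible, and the intervals $[t_P/2,t_P]$ cover $(0,t(x)/2]$. Group these cubes according to the associated $Q\in\mathcal S$. Each group consists of consecutive scales, so it contributes at most $Ca_Q$. The scales in $[t(x)/2,2t(x)]$ contribute at most $CMF(x)$, by (4.1). We may therefore take
$$S=C\,MF+C\sum_{Q\in\mathcal S}a_Q1_Q .$$
The norm bound follows by duality, since for $v\ge0$
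$$\sum_{Q\in\mathcal S}a_Q\int_Qv\le C\sum_{Q\in\mathcal S}\int_{Q\setminus Z_Q}MF\,Mv\le C\|F\|_p\|v\|_{p'}.\qquad∎$$

### 4.3. The manifold of flat scales

Call a critical pair *flat* if $\beta<\varepsilon_d$, where $\varepsilon_d$ is a small dimensional constant. Fix $\tau\in C_c^\infty(\mathbb R)$ with $\tau(s)=s-1$ on $[0,3]$. Define a smooth function on $\mathbb R^d\times(0,\infty)$ by
$$\Phi(x,t)=\int\eta_t(x-y)\,\tau(m(y)/t)\,dy .$$

Let $(x_0,t_0)$ be flat. Write $B_0=B_{x_0,t_0}$ and $\beta_0=\beta(x_0,t_0)$, and let $A$ attain the infimum defining $\beta_0$. Then $|m-A|\le\gamma t_0$ on $B_0$, outside an exceptional set of measure at most $\varepsilon_d|B_0|/\gamma$. For small $\varepsilon_d$, this is less than a quarter of the volume of any core $B'_{x,t}$ with $t\ge t_0/2$. Criticality then gives $|A-t_0|\le3\gamma t_0$ on $B_0$. Hence
$$|m-t_0|\le t_0/25\quad\text{on $B_0$, outside the exceptional set.}\tag{4.4}$$

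On the cylinder $\mathcal C=\frac14B_0\times[t_0/2,2t_0]$, the value of $\Phi$ depends only on $m|_{B_0}$. Replacing $m$ by $A$ would give $A(x)/t-1$. Differentiating under the integral, we get
$$\big|\nabla_{x,t}^j\big(\Phi-A/t+1\big)\big|\le C\beta_0t_0^{-j}\quad\text{on }\mathcal C\qquad(0\le j\le3).$$
For small $\varepsilon_d$, it follows that $\partial_t\Phi\le-c/t_0$ on $\mathcal C$, and that $\Phi$ changes sign on each vertical segment. So $\{\Phi=0\}\cap\mathcal C$ is a smooth graph $t=\rho(x)$ over $\frac14B_0$, with
$$|\nabla^j(\rho-A)|\le C\beta_0t_0^{1-j}\quad(0\le j\le3),\qquad|\rho-t_0|\le t_0/25.\tag{4.5}$$
Call this graph a *patch*, and call $(x_0,\rho(x_0))$ its *centre*.

Let $\Sigma$ be the union of all patches. Each patch is relatively open in $\{\Phi=0\}$, so $\Sigma$ is a smooth hypersurface, possibly empty or with many sheets. We use $x$ as a local coordinate on $\Sigma$ and write $\rho=t|_\Sigma$. Then $\nabla$, $\Delta$ and $dx$ are globally defined on $\Sigma$, and we may integrate by parts with compact supports.

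Choose a smooth $\chi:\mathbb R^d\times(0,\infty)\to[0,1]$ with $|\nabla^j\chi|\le C_jt^{-j}$, such that $\chi=1$ near every centre and $\chi$ is supported within hyperbolic distance $\gamma/100$ of the set of centres. Every zero $(x,t)$ of $\Phi$ in $\operatorname{supp}\chi$ then lies on a patch that extends over $B'_{x,t}$. In particular,
$$\Sigma\cap\operatorname{supp}\chi\cap\{\rho\ge s\}\ \text{ is compact for every }s>0.\tag{4.6}$$

At a point $(x,t)\in\Sigma$ define
$$\bar u=\langle u\rangle_{B'_{x,t}},\qquad v^*=\langle|v|\rangle_{2B_{x,t}},$$
$$b=\big||\nabla\rho|-1\big|+\rho|\nabla^2\rho|+\rho^2|\nabla^3\rho|+\sum_{j=1}^3\rho^j|\nabla^j\chi| .$$
By (4.5), $b\le C$.

**Lemma 8.**

(i) *At each $(x,t)\in\Sigma$ we have $t^{-d}|\Lambda|(B'_{x,t})+t^{-2}b\,\bar u\le CF^*$.*

(ii) *For $q>1$ we have $\int_\Sigma(v^*)^q\le C_q\int_{\mathbb R^d}|v|^q$.*

(iii) *$\int_\Sigma\rho^{-2}\bar u^p<\infty$.*

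*Proof.* Let $(x,t)$ lie on the patch of $(x_0,t_0)$.

(i) By (4.4), $(x,0.9t_0)$ is clear and $(x,1.1t_0)$ is not. By $(*)$ there is a critical pair $(x,t')$ between them. We have $B'_{x,t}\subset\frac12B_{x,t'}$ and $B_{x,t'}\subset2B_{x,t}$. So the bound for $\Lambda$ follows from (4.1).

If $(x,t')$ is flat, then $(x,t)$ is the centre of its patch, because $\Phi(x,t)=0$ and $t'/2\le t\le2t'$. Then $\chi=1$ nearby, and (4.5) gives $b\le C\beta(x,t')$. If $(x,t')$ is not flat, the same bound holds because $\beta(x,t')\ge\varepsilon_d$. In both cases $b\le Ct^2\kappa$ throughout $B'_{x,t}$, which proves (i).

(ii) By (4.4), $t/2\le m\le2t$ on at least half of $B'_{x,t}$. Therefore
$$v^*(x,t)^q\le Ct^{-d}\int_{\{y:\ |y-x|<t,\ t/2\le m(y)\le2t\}}(Mv)^q\,dy .$$
Two points of $\Sigma$ over the same $x$ have heights in ratio at least $3/2$, because each vertical segment of $\mathcal C$ contains only one zero of $\Phi$. So, for fixed $y$, the integral of $t^{-d}$ over
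$$\{(x,t)\in\Sigma:|x-y|<t,\ m(y)/2\le t\le2m(y)\}$$
is bounded. Fubini's theorem gives (ii).

(iii) We have $u=Gf\in L^p$. Testing the equation with bounded Lipschitz truncations of $u^{p-1}$ shows that $v=u^{p/2}\in H^1_0(\Omega)$. By (G), the function $z=(|\nabla v|+v/m)1_\Omega$ is in $L^2$.

Let $q=2d/(d+2)$. Since $0<m\le2t$ on half of the core, the Sobolev–Poincaré inequality gives
$$t^{-2}\bar u^p\le t^{-2}\langle v^2\rangle_{B'_{x,t}}\le C\big((z^q)^*\big)^{2/q}.$$
Now apply (ii) with exponent $2/q$. ∎

On $\Sigma$ put $\hat u(x,t)=u_t(x)$ and $U=\chi\hat u$. By (4.2) and Lemma 8(i), every derivative of $u_t(x)$ of order $j\le3$ that contains $\partial_t$ or $\Delta_x$ is $O(\rho^{2-j}F^*)$ on $\Sigma$. The chain rule gives
$$\nabla^j\hat u=(\nabla_x^ju_t)|_{t=\rho}+O(\rho^{2-j}F^*)\qquad(j\le3).\tag{4.7}$$
Also, every derivative of $u_t(x)$ of order $j$ is $O(\rho^{-j}\bar u)$. Each derivative of $\chi$ brings a factor $b$. Hence
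$$|\nabla^jU|\le C\rho^{-j}\bar u\quad(j\le3),\qquad|\Delta U|+\rho|\nabla\Delta U|+b\rho^{-2}\bar u\le CF^*.\tag{4.8}$$

### 4.4. The Hessian estimate on $\Sigma$

**Lemma 9.** $\|\nabla^2U\|_{L^p(\Sigma)}\le C\|F^*\|_{L^p(\Sigma)}$.

*Proof.* All norms and integrals are over $\Sigma$. Put
$$n=\nabla\rho,\qquad W=\rho\nabla(U/\rho),\qquad w=n\cdot W .$$
Then $|W|+\rho|\nabla W|\le C\bar u/\rho$, and
$$\partial_jW_i=\partial_{ij}U-n_iW_j/\rho-U\,\partial_{ij}\rho/\rho.\tag{4.9}$$
Taking the trace and using (4.8) gives $\operatorname{div}W=-w/\rho+O(F^*)$. Applying $\partial_j$ to (4.9) and summing over $j$ then gives
$$\Delta W=2\rho^{-2}wn+O(F^*/\rho).\tag{4.10}$$
With $\mathcal L=-\Delta+2\rho^{-2}$, it follows that
$$|\mathcal Lw|\le CF^*/\rho.\tag{4.11}$$

Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. Put $\zeta_s=\zeta(\rho/s)$. By (4.6), $\zeta_sU$ has compact support.

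**Step 1: $\|w/\rho\|_p\le C\|F^*\|_p$.** We have $\mathcal L\rho=2/\rho+O(b/\rho)$ and $\mathcal L(1/\rho)=O(b/\rho^3)$. So, for $\varepsilon>0$, the function $\phi=\rho+\varepsilon/\rho$ satisfies $\mathcal L\phi\ge-Cb\phi/\rho^2$.

Let $\Psi=|w|^p\phi^{1-p}$. As a function of $(w,\phi)$, it is convex, $C^1$ and homogeneous of degree one. Hence, in distributions,
$$\mathcal L\Psi\le p|w/\phi|^{p-1}|\mathcal Lw|-(p-1)|w/\phi|^p\mathcal L\phi\le C|w/\phi|^{p-1}F^*/\rho .$$
Here we used (4.11) and $b|w|\le C\rho F^*$.

Test this inequality against $\rho\zeta_s$, noting that
$$\mathcal L(\rho\zeta_s)=2\zeta_s/\rho+O(b/\rho)+O\big(\rho^{-1}1_{\{s\le\rho\le2s\}}\big).$$
This gives
$$2\int\zeta_s\Psi/\rho\le C\int|w/\phi|^{p-1}F^*+C\int_{\{s\le\rho\le2s\}}\Psi/\rho .$$

By Lemma 8(iii),
$$I:=\int\Psi/\rho\le C\varepsilon^{1-p}\int\rho^{-2}\bar u^p<\infty.$$
So the integral over $\{s\le\rho\le2s\}$ tends to zero as $s\to0$. Since $|w/\phi|^p\le\Psi/\rho$, Hölder's inequality gives $I\le CI^{1/p'}\|F^*\|_p$. Divide by $I^{1/p'}$ and let $\varepsilon\to0$.

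**Step 2: $\|W/\rho\|_p\le C\|F^*\|_p$.** For smooth $z$ supported in $\operatorname{supp}\chi$,
$$\|\nabla z\|_p\le C(\|z/\rho\|_p+\|\rho\Delta z\|_p).\tag{4.12}$$
This follows by summing the interior elliptic estimate over a bounded-overlap cover by coordinate balls of radius comparable to $\rho$. By (4.11) and Step 1, it gives $\|\nabla w\|_p\le C\|F^*\|_p$.

The field $X=W/\rho$ is a gradient, and $n\cdot X=w/\rho$. Therefore
$$Y:=\rho(n\cdot\nabla)X=\nabla w-wn/\rho-\rho(\nabla^2\rho)X .$$
Since $b|X|\le CF^*$, we get $\|Y\|_p\le C\|F^*\|_p$.

Now integrate the identity
$$\operatorname{div}(\rho\zeta_s|X|^pn)=\Big(\zeta_s+\frac\rho s\zeta'(\rho/s)\Big)|n|^2|X|^p+\zeta_s\rho\,\Delta\rho\,|X|^p+p\zeta_s|X|^{p-2}X\cdot Y .$$
The left side has integral zero, and $\zeta'\ge0$. Hence
$$\int\zeta_s|X|^p\le C\int\zeta_s|X|^{p-1}(|Y|+F^*).$$
Apply Hölder's inequality and let $s\to0$.

**Step 3.** By (4.10), (4.12) and Step 2, $\|\nabla W\|_p\le C\|F^*\|_p$. The lemma now follows from (4.9). ∎

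### 4.5. Proofs of Theorem 1 and Corollary 2

For almost every $x\in\Omega$ we have $\nabla^2u_s(x)\to\nabla^2u(x)$ as $s\to0$. By Lemma 7,
$$|\nabla^2u(x)|\le S(x)+|\nabla^2u_t(x)|\qquad(0<t\le2t(x)).$$

If the critical pair $(x,t(x))$ is not flat, take $t=t(x)$. Then $\kappa\ge\varepsilon_dt^{-2}$ on $B_{x,t}$, so
$$|\nabla^2u_t(x)|\le Ct^{-2}\langle u\rangle_{B_{x,t}}\le CMF(x).$$

If it is flat, let $(x,t)$ be the centre of its patch. Then $t\le2t(x)$ and $\chi=1$ near $(x,t)$. By (4.7),
$$|\nabla^2u_t(x)|\le|\nabla^2U(x,t)|+CF^*(x,t).$$

Integrating in $x$ and using Lemmas 7, 8(ii) and 9, we get
$$\int_\Omega|\nabla^2u|^p\le C\int_\Omega(S+MF)^p+C\int_\Sigma\big(|\nabla^2U|+F^*\big)^p\le C\|F\|_p^p .$$
Together with Section 3, this proves Theorem 1. ∎

For Corollary 2(a), the closed graph theorem shows that regularity is equivalent to a bound $\|Gf\|_{W^{2,p}}\le C_\Omega\|f\|_p$. By linearity and density, this bound and the bound for $\kappa G$ need only be checked for bounded $f\ge0$. For such $f$, Theorem 1 applies to $u=Gf$.

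For (b), apply the first inequality of Theorem 1 to $u+v$, which lies between $0$ and $2u$. Then apply the second inequality to $u$. ∎

## 5. The testing conditions

Constants may now depend on $\Omega$.

### Proof of Theorem 3(a)

**The upper bound for $\nabla^2u$.** For $z\in\Omega$ let $s(z)$ be the least $r>0$ with $|B(z,r)\setminus\Omega|=\varepsilon|B(z,r)|$. For small $\varepsilon$, the exterior corkscrew condition gives $\delta\le s\le2\delta$.

If $H=\{A>0\}$ with $|\nabla A|=1$, then $|B(z,r)\setminus H|/|B(z,r)|=V(A(z)/r)$. Here $V$ is a fixed nonincreasing function with $V'<0$ on $(-1,1)$. For small $\varepsilon$ we have $V(\lambda)=\varepsilon$ for some $\lambda\in(\frac12,1)$.

The function $\tilde m=\lambda s$ satisfies (G), because exterior corkscrews give $m\le C\delta$. So Section 4 applies with $\tilde m$ in place of $m$. Let $\tilde\kappa$ be the resulting weight.

Since $\tilde m\le2\delta$, the ball of every clear pair lies in $\Omega$. So the capacity term vanishes.

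Let $(x,t)$ be critical and let $y,z\in B_{x,t}$. Then $\delta(y)\approx s(z)\approx t$ and $B(z,s(z))\subset B(y,3\delta(y))$. If $H$ is optimal for $\beta_\Omega(y)$, then
$$|V(A(z)/s(z))-V(\lambda)|\le C\beta_\Omega(y),$$
and hence $\min\{1,|A(z)-\tilde m(z)|/t\}\le C\beta_\Omega(y)$. Averaging in $z$ gives $\tilde\kappa\le C\beta_\Omega/\delta^2$, as required.

**The lower bound.** Let $u\in W^{2,p}(\Omega)$. Let $\tilde u\in W^{2,p}(\mathbb R^d)$ be its Jones extension [Jo], and put $\tilde g=|\nabla^2\tilde u|$.

Fix a typical $x$ with $u(x)>0$, and normalize $u(x)=\delta(x)=1$. Let $H=\{A_x>0\}$. If $A_x$ is constant, use instead a half-space containing $B(x,3)$.

Let $y=x+se$ with $s<3$. If $y\in\Omega\setminus H$, then $A_x(y)\le0\le\tilde u(y)$, and Taylor's formula for $\tilde u$ gives $|A_x(y)|\le9M_e\tilde g(x)$. If $y\in H\setminus\Omega$, the same bound follows from (2.2).

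For every real $c$ and every $r>0$, the set $\{s\in[0,3]:|1+cs|\le r\}$ has length at most $Cr$. Integrating in $e$ and undoing the normalization gives $\beta_\Omega u/\delta^2\le C\mathcal M\tilde g$ almost everywhere. ∎

### Proof of Theorem 3(b) and (c)

Put $k=\beta_\Omega/\delta^2$ and $h(x)=\omega(B(x,2\delta(x)))\,\delta(x)^{2-d}$, so that $d\mu=(kh)^p\,dx$.

Below, $Q$ denotes a cube that meets $\partial\Omega$ and has side $r_Q\le C\operatorname{diam}\Omega$. Put $h_Q=\omega(3Q)r_Q^{2-d}$. We use the following standard facts about NTA domains [JK1].

1. The measure $\omega$ is doubling, and $Gf\approx h$ for each nonzero $f$ with $0\le f\in C_c^\infty(\Omega)$.
2. For some $\alpha>0$ we have $h\le C(\delta/r_Q)^\alpha h_Q$ on $Q\cap\Omega$. There is a ball $B_Q\subset3Q\cap\Omega$, of radius comparable to $r_Q$, on which $\delta\approx r_Q$ and $h\approx h_Q$.
3. Put $r=|x-y|+\delta(x)+\delta(y)$ and $K(x,y)=h(x)h(y)\,r^{d-2}/\omega(B(x,2r))^2$. Then
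$$cK(x,y)\le G(x,y)\le CK(x,y)+C\delta(x)|x-y|^{1-d}1_{\{|x-y|<\delta(x)/2\}} .$$

The third fact follows from the boundary Harnack principle, used in each variable to move $x$ and $y$ to corkscrew points at scale $r$; compare [Bo].

Part (b) follows from (a) and fact 1. By (a), regularity is equivalent to boundedness of $kG$ on $L^p$. It remains to compare this with (1.1).

**Necessity.** Suppose $kG$ is bounded. Then $\mu(\Omega)<\infty$ by fact 1. Applying the adjoint of $kG$ to $(kh)^{p-1}1_R$ gives
$$\|v\|_{p'}^{p'}\le C\mu(R),\qquad v=G(k^ph^{p-1}1_R).$$
For $Q\in\mathcal D(R)$, facts 2 and 3 give $v\ge c\mu(Q)/\omega(3Q)$ on $B_Q$. These balls have bounded overlap, so (1.1) follows.

**Sufficiency.** Since $k\le C\delta^{-2}$, the last term in fact 3 contributes at most $CMf$ to $kGf$.

There are $3^d$ shifted dyadic grids such that every ball lies in a cube of comparable size from one of them. By doubling,
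$$K(x,y)\le C\sum_Q\frac{h(x)h(y)}{h_Q\,\omega(3Q)}1_Q(x)1_Q(y),$$
where $Q$ runs over these grids. For $f,v\ge0$, Hölder's inequality gives
$$\int\frac{Kf}h\,v\,d\mu\le C\Big(\sum_Q|Q|\Big(\frac{\int_Qv\,d\mu}{\omega(3Q)}\Big)^{p'}\Big)^{1/p'}\Big(\sum_Q\int_Q(hf/h_Q)^p\Big)^{1/p}.$$

By fact 2, the second factor is at most $C\|f\|_p$.

For the first factor we use the dyadic Carleson embedding theorem. It states that if $\sum_{Q\subset R}a_Q\le C\mu(R)$ for all dyadic $R$, then
$$\sum_Qa_Q\Big(\frac1{\mu(Q)}\int_Qv\,d\mu\Big)^{p'}\le C\int v^{p'}d\mu .$$
Take $a_Q=|Q|(\mu(Q)/\omega(3Q))^{p'}$. The hypothesis is (1.1), apart from the boundedly many cubes of side larger than $\operatorname{diam}\Omega$. Those satisfy $a_Q\le C\mu(Q)$ because $\mu(\Omega)<\infty$.

By duality, $\|kKf\|_p=\|Kf/h\|_{L^p(\mu)}\le C\|f\|_p$. ∎

### Proof of Theorem 4

The Green function is conformally invariant, and
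$$G_{\mathbb D}(z,w)\ge c\,\frac{(1-|z|)(1-|w|)}{|1-z\bar w|^2}.$$
Let $x=\varphi(z)$ and $y=\varphi(w)$. By Koebe's theorem, the reverse inequality holds when $|x-y|\ge\delta(x)/2$, and otherwise $G(x,y)\le C\delta(x)/|x-y|$. Since $\kappa\le C\delta^{-2}$, the latter region contributes at most $CMf$ to $\kappa Gf$.

Substitute $f(\varphi(w))=(1-|w|)^{p'-1}v(w)$. Then $\kappa G$ is bounded on $L^p(\Omega)$ if and only if $v\mapsto P(v\sigma_1)$ is bounded from $L^p(\sigma_1)$ to $L^p(\sigma_2)$. The stated conditions are necessary, by testing this operator and its adjoint on indicator functions.

Conversely, $|1-z\bar w|^{-2}$ is comparable to $\sum_I|I|^{-2}1_{S_I}(z)1_{S_I}(w)$. Here $I$ runs over two dyadic systems of arcs, and $S_I$ is the Carleson box over $I$. A positive dyadic operator is bounded between two weighted $L^p$ spaces if and only if it and its adjoint satisfy the testing conditions on the sets of the dyadic family [LSU, Tr]. Corollary 2(a) completes the proof. ∎

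### Example: polygons

Suppose a polygon has a vertex of angle $\alpha\ne\pi$ at the origin. Near the vertex, $\beta_\Omega$ is nonzero, homogeneous of degree zero, and supported where $\delta\ge c|x|$. Also $\omega(B(0,r))\approx r^{\pi/\alpha}$. So $\mu$ is finite near the vertex exactly when
$$\lambda:=2+p(\pi/\alpha-2)>0 .$$

In that case only boundedly many cubes of each generation contribute to (1.1). Each contributes at most $C\mu(Q)(\mu(Q)/r_Q^\lambda)^{p'-1}$, where $\mu(Q)\le\min\{\mu(R),Cr_Q^\lambda\}$. Summing two geometric series gives (1.1).

For $p=2$ the condition $\lambda>0$ reads $\alpha<\pi$. This recovers the self-adjointness criterion of Birman and Skvortsov from which [Po] starts.
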